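\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}

\title{Differential Galois groups of $A$-hypergeometric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorem of Beukers and Heckman to every nonresonant regular $A$-hypergeometric system. When the monodromy is not virtually abelian, we compute the derived identity component of the Galois group from the gamma factors of the system. No pseudo-reflection is assumed to exist.
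\end{abstract}

\maketitle

\section{Introduction}

Beukers and Heckman \cite{BH89} found the differential Galois groups of the equations ${}_NF_{N-1}$. A primitive hypergeometric group is finite modulo scalars, or else it is, up to scalars and finite index, dense in $SL_N$, $Sp_N$ or $SO_N$. The parameters decide which. In several variables, such results are known for particular families. Sasaki \cite{Sas80} treated the Appell systems for general parameters, Deligne and Mostow \cite{DM86} studied Lauricella's $F_D$, and Goto and Koike \cite{GK20} treated Lauricella's $F_C$. For the $A$-hypergeometric systems of \cite{GKZ89}, which contain all of these, one knows when the monodromy is irreducible \cite{GKZ90,SW12}, and one can sometimes compute or compare monodromy groups \cite{Beu16,FM20}. Their Zariski closure has remained undetermined.

There are two obstacles. First, the proof in one variable starts from a pseudo-reflection. If the $A$-discriminant is not a hypersurface, the local monodromies need not supply one. This happens already for Kamp\'e de F\'eriet series. Second, one has to recognize imprimitive systems without knowing generators of the monodromy group.

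Let $A\subset\Z^d$ be a finite set which generates $\Z^d$ and lies on an affine hyperplane missing the origin. Let $\beta\in\C^d$ be \emph{nonresonant}: no element of $\beta+\Z^d$ lies in the span of a facet of $A$. The system $M_A(\beta)$ is given by the operators
\[
\partial^{u_+}-\partial^{u_-}\quad(u\in L=\ker_\Z A),\qquad \sum_{a\in A}a\,y_a\partial_a-\beta .
\]
Its solution space $V$ has dimension $N=\vol A$, and its Galois group $G$ is the Zariski closure of the monodromy. We write $H(A,\beta)$ for the derived group of the identity component of $G$.

We call $A$ \emph{connected} if it is not the disjoint union of two nonempty sets with independent spans. For such a union the system is an exterior tensor product and $H$ is the product of the two groups. It is therefore enough to consider connected $A$. Put
\[
Q=\{(e^{2\pi i u_a})_{a\in A} : Au=\beta\}\subset(\C^*)^A,
\]
a coset of the torus $L\otimes\C^*$. A \emph{wall} is a component of one of the hypersurfaces $q_a=1$ in $Q$. It is labelled by the primitive element of $\Hom(L,\Z)$ of which $u\mapsto u_a$ is a positive multiple. Walls are always taken with their labels and multiplicities. A point $p\in Q$ is a \emph{center} if $q\mapsto p^2/q$ permutes the walls of each label. The pair $(A,\beta)$ is \emph{reduced} if no nontrivial translation of $Q$ does so.

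\begin{theorem}\label{thm:reduced}
Let $A$ be connected, $\beta$ nonresonant and $(A,\beta)$ reduced, and assume that $H=H(A,\beta)$ is nontrivial. Then $H$ is $SL_N$, $Sp_N$ or $SO_N$ in its standard representation. If the walls have no center, then $H=SL_N$. If $N>2$ and $p$ is a center, then $H=SO_N$ when
\[
\#\{a\in A: p_a\neq1\}\equiv d \pmod 2,
\]
and $H=Sp_N$ otherwise.
\end{theorem}

In \S\ref{sec:red} we attach to each connected $(A,\beta)$, by an explicit finite procedure, a reduced pair $(A_0,\beta_0)$ of some rank $N_0$.

\begin{theorem}\label{thm:general}
Let $A$ be connected and $\beta$ nonresonant. Then
\[
H(A,\beta)=H(A_0,\beta_0)^{N/N_0},
\]
with one factor acting on each summand of $V=(\C^{N_0})^{\oplus N/N_0}$.
\end{theorem}

The case $H=1$ is that of virtually abelian monodromy, and we do not list these systems. For rational $\beta$ they are the systems with algebraic solutions, by \cite[4.2.9]{Del71}; see \cite{Beu10} for a criterion.

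\subsection*{Outline}
Section~\ref{sec:pre} collects facts on discriminants, and Section~\ref{sec:red} deals with the walls. In Section~\ref{sec:lines} we restrict the system to lines parallel to the axes and prove that $H$ is irreducible. Section~\ref{sec:def} finds substitutes for the missing pseudo-reflection. Both theorems are proved in Section~\ref{sec:groups}, and Section~\ref{sec:kdf} works out an example.

\section{Preliminaries}\label{sec:pre}

Let $x_a$ be the coordinates dual to the coordinates $y_a$ of $\C^A$, and let $T=(\C^*)^d$ act through the characters in $A$. We regard a face $F$ as a subset of $A$, and normalize its volume by the lattice $\Z F$. The toric cone $X_A$ has an orbit $O_F$, with closure $X_F$, consisting of its points with support $F$. The dual cone $\nabla_F\subset\C^A$ of $X_F$ is the closure of
\[
\Big\{y : \sum_a x_ay_a\,a=0\text{ for some }x\in O_F\Big\}.
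\]
If it is a hypersurface, then $F$ is \emph{nondefective}, and its equation $D_F$ involves exactly the variables of $F$. For a vertex $b$ we have $D_b=y_b$.

Let $m(F)=m(A,F)$ be the order of the torsion of $\Z A/\Z F$, multiplied by the subdiagram volume of the image of $A\setminus F$ in the torsion-free quotient \cite[Ch.~5]{GKZ94}. Thus $m(A,A)=1$. Let $U$ be the complement of the zero set of
\[
E_A=\prod_{F\text{ nondefective}}D_F^{m(F)}.
\]
We use three known facts.

\begin{enumerate}
\item[(P1)] The Newton polytope of $E_A$ is the secondary polytope \cite[Ch.~10, Thms.~1.2, 1.4]{GKZ94}. In particular, $E_A$ has degree $N$ in each variable.
\item[(P2)] The module $M_A(\beta)$ is regular holonomic \cite{Hot98}. It is simple, and it is the Fourier transform of the direct image of the connection $t^{-\beta}$ on $O_A$ \cite{GKZ90,SW12}. Hence it depends only on $\beta$ modulo $\Z^d$, its dual is $M_A(-\beta)$, and it corresponds to the intersection complex of the irreducible local system $V$ on $U$.
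\item[(P3)] Apart from the zero section, its characteristic cycle is the sum, over all nonempty faces, of the conormal varieties of the $\nabla_F$ with multiplicities $m(F)$ \cite{GKZ89}, \cite[Cor.~4.12, Thm.~4.21]{SW08}.
\end{enumerate}

Write $\drop(g)=\rank(g-1)$. A \emph{meridian} of a nondefective face $F$ is the monodromy of a small loop around $\nabla_F$. By (P2) and (P3), its drop is $m(F)$. We call it \emph{nontoric} if $F$ is not a vertex.

\begin{lemma}\label{lem:vol}
Let $F$ be a face of $A$.
\begin{enumerate}
\item Let $\tau$ be a maximal simplex of $F$ in a triangulation of $A$. Then $\sum_{\sigma\supset\tau}\vol\sigma\ge m(F)\vol\tau$, where $\sigma$ runs over the maximal simplices of $A$. For a suitable triangulation, equality holds.
\item If $F'\subset F$ is a face, then $m(A,F')\ge m(A,F)\,m(F,F')$.
\item If $b\in F$, then $N\ge m(F)\vol F+\sum m(F')$. The sum runs over the nondefective faces $F'\ni b$ which are not contained in $F$.
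\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\bar\sigma$ be the image of $\sigma$ in the torsion-free quotient of $\Z A/\Z F$. Then $\vol\sigma$ is $\vol\tau\cdot\vol\bar\sigma$ times the order of the torsion. The cones over the $\bar\sigma$ subdivide the cone over the image of $A$, and each $\bar\sigma$ contains the part of its cone which lies below the Newton diagram. This gives the inequality. Lift $F$ to height one and the other points to height zero. In the resulting subdivision, the cells containing $F$ correspond to the bounded facets of the diagram. Any refinement gives equality.

(2) Take a triangulation giving equality for $F'$. Apply (1) first to $F\subset A$ and then to $F'\subset F$.

(3) By (2), $E_F^{m(F)}$ divides $E_A$. Compare degrees in $y_b$, using (P1).
\end{proof}

The set $T\cdot(L\otimes\C)$ is dense in $\nabla_A$. Fix a general point $y^0\in L\otimes\C$, let $\Lambda$ be the conormal space of $\nabla_A$ at $y^0$, and put $c=\dim\Lambda$. By biduality, $(1,\dots,1)\in\Lambda\subset X_A$. Divide $A$ into \emph{classes} $A_1,\dots,A_k$, two elements being in one class if their coordinates agree on $\Lambda$. The corresponding linear forms $\xi_1,\dots,\xi_k$ on $\Lambda$ are pairwise nonproportional.

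The binomial equations of $X_A$ and unique factorization give $\sum_{a\in A_i}u_a=0$ for all $u\in L$. So the indicator function of each class is the restriction of a linear function on $\Z^d$. This is the familiar Cayley structure of a defective collection; compare \cite{FI21}. A \emph{contact face} is a minimal support of a nonzero vector in $\Lambda$. If $c=1$, the only contact face is $A$.

\begin{lemma}\label{lem:contact}
\begin{enumerate}
\item We have $y^0\in\nabla_F$ if and only if $F$ is the support of a vector in $\Lambda$. In that case $\nabla_F$ is smooth at $y^0$, with conormal space $\Lambda_F=\Lambda\cap\C^F$. Thus the contact faces are the nondefective faces with $\nabla_F\supset\nabla_A$.
\item If $A$ is connected, any two of its elements lie in a common contact face.
\item If $A$ is connected and $N>2$, every nontoric meridian has drop less than $N/2$.
\end{enumerate}
\end{lemma}

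\begin{proof}
(1) Since $\ker F\subset\ker A$, the projection to $\C^F$ satisfies
\begin{equation}\label{eq:proj}
\pr_F(\nabla_F)\subset\overline{\pr_F(\nabla_A)}.
\end{equation}
If $y^0\in\nabla_F$, then $\nabla_A\subset\nabla_F$, so equality holds in \eqref{eq:proj}. Then $y^0$ projects to a general point. By generic smoothness the conormal space there is $\Lambda_F$, and it meets $O_F$. Conversely, any $x\in\Lambda$ annihilates the tangent space of $Ty^0$, that is, $\sum x_ay^0_a\,a=0$. If $x$ has support $F$, this gives $y^0\in\nabla_F$.

(2) Otherwise the matroid whose circuits are the contact faces is disconnected. Then $\Lambda=\Lambda_F\oplus\Lambda_{F'}$ for a partition $A=F\sqcup F'$. By (1), $\nabla_A=\nabla_F\cap\nabla_{F'}$. Dualizing gives $X_A=X_F\times X_{F'}$, so $A$ is not connected.

(3) This is clear for $F=A$. Otherwise $\vol F\ge2$, and by (2) the sum in Lemma~\ref{lem:vol}(3) is not empty.
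\end{proof}

If a contact face $F$ has volume two, then $X_F$ is a quadric $x_1x_2=x_3x_4$ or $x_1x_2=x_3^2$. Hence $F$ contains at most two classes. If it contains two, they are opposite edges of a square.

\section{Reductions}\label{sec:red}

Let $A$ be connected with $|A|>1$. Let $S=(\C^*)^A/T$, a torus with character lattice $L$. Choose $\gamma$ with $A\gamma=\beta$. After twisting by $y^{-\gamma}$, the system descends to a simple $D$-module $\cM$ on $S$. The image of $\nabla_A$ in $S$ has trivial stabilizer, because the stabilizer of $X_A$ is $T$. The images of the other $\nabla_F$ are invariant under subtori of positive dimension. So the image of $\nabla_A$ is determined by $\cM$.

We use the Mellin transform of \cite{LS91}. Inverting the nonzero polynomials in the invariant vector fields of $S$ turns $\cM$ into a difference module of rank one. It is defined by
\[
\Phi(u)=\prod_{a}\Gamma(1+u_a)^{-1}
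\]
on the affine space $\mathcal U=\{Au=\beta\}$, on which $L$ acts by translations. Two nonzero submodules of this localization intersect nontrivially, so $\cM$ is its only simple submodule. It follows that two such modules agree up to a translation of $S$ if and only if $\Phi/\Phi'$ is the product of a rational, an exponential and an $L$-periodic function.

This happens if and only if the walls agree. Sufficiency is Gauss's multiplication formula. For necessity, let $\ell$ be primitive, and consider the hyperplanes $\ell(u)=e+j$, $j\in\Z$, which lie over one hypersurface of $Q=\mathcal U/L$. For $j\ll0$, the order of $\Phi$ along them counts the walls there with label $\ell$. For $j\gg0$, it counts those with label $-\ell$. The difference of these two numbers is not changed by the three kinds of factors, and one of the numbers is zero. Indeed, complements of faces are the supports of nonnegative relations among the forms $u_a$ on $L$. So nonresonance says precisely that
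\begin{equation}\label{eq:nonres}
\text{the labels of the walls through any point satisfy no positive relation.}
\end{equation}

\begin{lemma}\label{lem:walls}
Let $\chi$ range over the characters of $\pi_1((\C^*)^A)$.
\begin{enumerate}
\item If $V\simeq V\otimes\chi$ for some $\chi\ne1$, then $(A,\beta)$ is not reduced.
\item We have $V^*\simeq V\otimes\chi$ for some $\chi$ if and only if the walls have a center.
\item Let $K$ be the finite group of translations preserving the walls. There are a connected collection $A'$, possibly with repeated points, and a nonresonant $\beta'$, such that a translate of $\cM$ is the direct image of the corresponding module $\cM'$ under an isogeny $S'\to S$ of degree $|K|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Twisting by $\chi$ translates $Q$ together with its walls. Dualizing inverts them and keeps the labels. This gives (1), where $\chi$ is trivial on $\pi_1(T)$ because that group acts by scalars. It also gives (2), since a translation of $S$ preserving the image of $\nabla_A$ is trivial.

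For (3), write $Q/K=\mathcal U/L'$. The walls descend to $Q/K$. For each wall there, choose an affine function $u'_j$ on $\mathcal U$ whose linear part is its label, primitive on $L'$, and which is integral exactly over that wall. The linear parts sum to zero. They generate $\Hom(L',\Z)$, since no nontrivial translation of $Q/K$ preserves the walls. Hence the $u'_j$ identify $L'$ with $\ker_\Z A'$ and $\mathcal U$ with $\{A'u'=\beta'\}$, for some $A'$ and $\beta'$.

Connectedness depends only on the directions of the labels, and \eqref{eq:nonres} is inherited. The direct image of $\cM'$ is semisimple and embeds in its rank one localization, so it is simple. That localization is defined by $\Phi'$ with the action of $L$. By Gauss's formula, it is the localization of a translate of $\cM$.
\end{proof}

If $A'$ has two equal points $a,a'$, its system is the pullback under $y_a+y_{a'}$ of the system with one copy removed. We apply Lemma~\ref{lem:walls}(3) and remove repetitions, and we repeat this as long as $K\neq1$. The rank decreases at each round. The final pair is the \emph{reduction} $(A_0,\beta_0)$; a single point counts as reduced.

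\begin{lemma}\label{lem:sign}
Let $p=e^{2\pi i\gamma}$ be a center, and let $\nu=\#\{a:p_a=1\}$. Then the local system of $\cM$ carries a nondegenerate form of symmetry $(-1)^{|A|-d+\nu}$.
\end{lemma}

\begin{proof}
By the discussion above, $\cM$ is self-dual. Let $\epsilon$ be the symmetry of the form, and let $P$ be the perverse sheaf of $\cM$. By (P2), $\cM$ is the direct image under $(\C^*)^A\to S$ of the connection $\prod y_a^{-\gamma_a}e^{y_a}$, and the map forgetting proper supports is an isomorphism.

Let $\chi$ vary in the formal neighborhood of $1$ in $L\otimes\C^*$. For the connection $y^{-s}e^y$ on $\C^*$, the map $H^1_c\to H^1$ is a map of lines, given by $1-e^{2\pi is}$ up to a unit. By the K\"unneth formula, $H^0_c(S,P\otimes\chi)\to H^0(S,P\otimes\chi)$ is a map of line bundles, and it vanishes to order $\nu$ at $\chi=1$.

Let $e(\chi)$ generate the first bundle. By Poincar\'e duality, the function $f(\chi)=\langle e(\chi),e(\chi^{-1})\rangle$ also has order $\nu$ at $1$. Graded commutativity gives $f(\chi^{-1})=\epsilon(-1)^{\dim S}f(\chi)$. Compare the terms of lowest order.
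\end{proof}

\section{Coordinate Lines}\label{sec:lines}

An \emph{$a$-line} is a general line parallel to the $y_a$-axis. The fibration by such lines is the tool of Bessis's Zariski theorem \cite{Bes01}. Forsg{\aa}rd and Matusevich \cite{FM20} combined it with the degree count in (P1). We use the same two ingredients.

Call $g_1,\dots,g_s\in GL(V)$ \emph{independent} if the images of the $g_i-1$ form a direct sum, and the images of their transposes do so as well.

\begin{proposition}\label{pro:okubo}
Let $r_1,\dots,r_s$ be the meridians given by a standard system of loops on an $a$-line. They generate a normal subgroup $\Pi_a$ of the monodromy group. They are independent, and $\sum\drop(r_i)=N$.
\end{proposition}

\begin{proof}
The $a$-lines fiber a Zariski open subset of $U$, whose fundamental group surjects onto $\pi_1(U)$. So $\Pi_a$ is normal. The drops add up to $\deg_{y_a}E_A=N$. Since $V$ is irreducible and $\Pi_a\ne1$, this group has no invariants in $V$ or in $V^*$. So the images span $V$ and the transposed images span $V^*$. By dimension, both sums are direct.
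\end{proof}

Such tuples are said to be of Okubo type; see \cite{DR00}. The next lemma restricts the coverings from which $V$ can be induced. When we speak of the preimage of a line under a covering of $U$, we fill in the punctures over finite points.

\begin{lemma}\label{lem:cover}
Let $Z\to U$ be a finite covering. Suppose that, for every $a$, the preimage of an $a$-line is a disjoint union of affine lines, and that it is connected for at least one $a$. Then, for each vertex $b$ of $A$, all cycles of the local monodromy of $Z$ around $y_b=0$ have the same length.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of the Newton polytope of $E_A$. Let $\Omega_v\subset U\cap(\C^*)^A$ be the set where the term with exponent $v$ has larger modulus than the sum of the moduli of all other terms. It is the preimage of a convex set under $\Log$, so $\pi_1(\Omega_v)=\Z^A$. The generator $e_a$ is a circle on an $a$-line which encloses $v_a$ zeros of $E_A$.

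We claim that every $\pi_1(\Omega_v)$ is transitive on the sheets. This implies the lemma: if $v_b$ is minimal, then $e_b$ encloses only $y_b=0$, and all cycles of an element of a transitive abelian group have the same length.

The claim holds if $v_a=N$ and the $a$-line has connected preimage, because a polynomial is totally ramified at infinity. It remains to pass from a vertex $v$ to an adjacent vertex $v'$. Let $\eta$ be the primitive vector in the direction of $v'-v$. The terms of $E_A$ on this edge add up to $y^vf(y^\eta)$ for a polynomial $f$. Write $(\C^*)^A=\C^*\times T'$ with first coordinate $y^\eta$.

Let $\Delta\subset\C^*$ be a large annulus, with small discs around the roots of $f$ removed. Let $B\subset\Log T'$ be a large ball, placed far out in the normal cone of the edge. Then $\Omega=\Delta\times\Log^{-1}B$ lies in $U$. Its inner end lies in $\Omega_v$ and its outer end in $\Omega_{v'}$.

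The entries of $\eta$ sum to zero, so $\eta_a>0$ for some $a$. A suitable $a$-line meets $\Omega$ in a region $R$ which covers $\Delta$ cyclically with degree $\eta_a$. Hence $\pi_1(R)$ and $\pi_1(\Omega_{v'})$ generate $\pi_1(\Omega)$. The preimage of a disc under a polynomial is a union of discs. So $\pi_1(R)$ preserves each orbit of the outer circle of $R$, which is $e_a\in\pi_1(\Omega_{v'})$. The orbits of $\pi_1(\Omega_{v'})$ are therefore stable under $\pi_1(\Omega)$, and in particular under $\pi_1(\Omega_v)$.
\end{proof}

From here to the end of the proof of Theorem~\ref{thm:reduced}, we assume that $A$ is connected, $(A,\beta)$ is reduced, $N>2$, and the Lie algebra $\g$ of $H$ is nonzero. The group $G$ is reductive, so $\g$ is semisimple.

\begin{proposition}\label{pro:isotypic}
The $\g$-module $V$ is isotypic.
\end{proposition}

\begin{proof}
Otherwise, group the isotypic components into $n\ge2$ blocks which $G$ permutes primitively. Then $V$ is the direct image of a local system $V'$ of rank $n'=N/n\ge2$ under a covering $Z\to U$ of degree $n$ with no intermediate covering. Each $\Pi_a$ is trivial or transitive on the blocks.

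Suppose that $\Pi_a$ is transitive, and let $C$ be the preimage of an $a$-line. Let $\iota_i$ be $n$ minus the number of points of $C$ over the $i$th singular point. Let $d_i$ be the sum of the drops of $V'$ at these points. Then $\drop(r_i)=n'\iota_i+d_i$, and so
\[
n'\sum\iota_i+\sum d_i=nn'.
\]
Transitivity gives $\sum\iota_i\ge n-1$. If $\sum\iota_i=n$, then $C\simeq\C^*$ and $V'$ is unramified on $C$. Then $\Pi_a$ is a virtually abelian normal subgroup. It centralizes $\g$ and so fixes every block, a contradiction. Hence $C$ is an affine line and
\begin{equation}\label{eq:budget}
\sum d_i=n'.
\end{equation}
In particular, Lemma~\ref{lem:cover} applies to $Z$.

Suppose that $Z$ is branched along $\nabla_F$, where $F$ is not a vertex, and let $b$ be a vertex of $F$. Over the field $E=\C(y_a:a\ne b)$, the covering is given by a polynomial $y_b=f(z)$. By Lemma~\ref{lem:cover}, $f=\kappa f_1^l$ with $\kappa\in E$ and $f_1\in E[z]$ squarefree. The intermediate field $E(f_1)$ shows that $l=1$ or $l=n$. Since $f$ has a nonzero critical value, $l=1$. Thus $Z$ is unramified along $y_b=0$, and \eqref{eq:budget} gives $m(b)\le n'$.

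On the other hand, $m(b)\ge m(F)\ge n'$ by Lemma~\ref{lem:vol}(2). So $m(b)=n'$, and $d_i=0$ at all other singular points of the $b$-line. It follows that $m(F')\ge m(b)$ for every contact face $F'\ni b$.

Take a triangulation in which the star of $b$ has volume $m(b)$. For each such $F'$, choose a maximal simplex $\tau\ni b$ of $F'$. By Lemma~\ref{lem:vol}(1), $\tau$ is a basis of $\Z F'$ and lies in every maximal simplex of the star. These faces $F'$ cover $A$, by Lemma~\ref{lem:contact}(2). So the star is a single unimodular simplex, and $n'=1$. This is a contradiction.

Therefore $Z$ extends to a covering of $(\C^*)^A$. It is cyclic, so $V\simeq V\otimes\chi$ with $\chi\ne1$. This contradicts Lemma~\ref{lem:walls}(1).
\end{proof}

\begin{proposition}\label{pro:irr}
The $\g$-module $V$ is irreducible, and $G$ permutes the simple ideals $\g_1,\dots,\g_t$ of $\g$ transitively. If $t>1$, then no $\Pi_a$ normalizes $\g_1$.
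\end{proposition}

\begin{proof}
We first prove a claim. Suppose that $\Pi_a$ preserves a decomposition $V=V'\otimes V''$ and has no common eigenvector on $V'$. Then every nontoric meridian on the $a$-line is scalar on $V''$.

Write $r_i=r_i'\otimes r_i''$, and let $d_i$ be the least drop of a scalar multiple of $r'_i$. The hypothesis gives $\sum d_i\ge\dim V'$. Triangularizing $r_i''$ gives $\drop(r_i)\ge d_i\dim V''$. By Proposition~\ref{pro:okubo}, all these inequalities are equalities. If $r_i$ is nontoric, then $d_i<\frac12\dim V'$ by Lemma~\ref{lem:contact}(3). Only one multiple of $r_i'$ has such a small drop. So we may assume that $\drop(r'_i)=d_i$ and that $r_i''$ is unipotent. Then $r'_i$ has a Jordan block of size one for the eigenvalue $1$. This block makes the inequality strict unless $r''_i=1$. The claim follows.

Now let $\g'$ be the sum of one $G$-orbit of simple ideals. By Proposition~\ref{pro:isotypic}, there is a $G$-stable decomposition $V=V'\otimes V''$ with $\g'$ irreducible on $V'$ and trivial on $V''$. A normal subgroup is either scalar on $V'$, or the Lie algebra of its closure contains $\g'$. The second case holds for some $\Pi_a$. By the claim, the meridians of the contact faces through $a$ are scalar on $V''$. Hence they are not scalar on $V'$. By Lemma~\ref{lem:contact}(2), the second case holds for every $\Pi_a$.

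So the projective representation $V''$ factors through the abelian group $\pi_1((\C^*)^A)$. If $\dim V''>1$, commutators with a noncentral element define a character $\chi\neq1$ with $V\simeq V\otimes\chi$. By Lemma~\ref{lem:walls}(1), we conclude that $\dim V''=1$.

Finally, suppose that $t>1$ and that $\Pi_a$ normalizes $\g_1$. Apply the claim to the tensor factor belonging to $\g_1$ and to its complement. Then the nontoric meridians on the $a$-line are scalar, which is absurd.
\end{proof}

Thus $V=W_1\otimes\dots\otimes W_t$, where $\g_j$ acts on $W_j$ and all the $W_j$ have the same dimension $w$.

\begin{lemma}\label{lem:tensor}
Let $t>1$ and $1\ne g\in G$. Then $\drop(g)\ge N\min\{\frac1w,\frac12-\frac1{2w}\}$. In particular, $\drop(g)\ge N/4$ if $w=2$, and $\drop(g)\ge3$ if $N\ge9$.
\end{lemma}

\begin{proof}
We may assume that $g$ is not scalar. If $g$ preserves a factor and is not scalar on it, triangularizing $g$ on the other factors gives the first bound. Otherwise $g$ permutes some $l\ge2$ factors cyclically. On their product, an eigenspace has dimension at most the number of cyclic orbits on a product basis. This number is at most $(w^l+w)/2$, which gives the second bound.
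\end{proof}

\section{Defective Collections}\label{sec:def}

In this section we assume that $m(F)\ge2$ for every contact face $F$. In particular $c\ge2$. Call $r$ and $r'$ \emph{orthogonal} if $(r-1)(r'-1)=(r'-1)(r-1)=0$. Call them \emph{disjoint} if they are orthogonal and independent.

\begin{lemma}\label{lem:surface}
Consider a local system on the complement of $s\ge2$ smooth, pairwise transverse curves through the origin of a ball in $\C^2$. Let $r_1,\dots,r_s$ be standard meridians, so that their product is central. Let $\mu$ be the multiplicity of the cotangent space at the origin in the characteristic cycle of the intersection complex. Then $(r_1-1)(r_2-1)$ and $(r_2-1)(r_1-1)$ have rank at most $\mu$. If the $r_i$ are pairwise orthogonal, then $\mu=0$.
\end{lemma}

\begin{proof}
Put $\tau=r_1\cdots r_s$ and $\phi=\bigoplus\im(r_i-1)$. Define an endomorphism $\Theta$ of $\phi$ by
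\[
\Theta(v)_i=(\tau-1)v_i-(r_i-1)\sum_j r_1\cdots r_{j-1}v_j .
\]
Its kernel is the space of cocycles of the local fundamental group which are coboundaries on each meridian. If the local system has rank $n$, the stalk of the intersection complex at the origin therefore has Euler characteristic $n-\dim\ker\Theta$. A general nearby disc has Euler characteristic $n-\dim\phi$. The difference is $\mu$, so $\mu=\rank\Theta$. The two products have the ranks of two blocks of $\Theta$. In the orthogonal case, $\Theta=0$.
\end{proof}

\begin{proposition}\label{pro:two}
If $c=2$, then $N\ge10$, and $G$ contains an element of drop one or two.
\end{proposition}

\begin{proof}
The contact faces are $F_i=A\setminus A_i$, and $k\ge3$ since $A$ is connected. Apply Lemma~\ref{lem:surface} to a slice transverse to $\nabla_A$ at $y^0$. Here $\mu=m(A,A)=1$. We may rotate a standard system cyclically, and we may interchange commuting neighbors. So there is a standard system in which $r_1$ and $r_2$ are not orthogonal.

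Let $r_k$ belong to $F_k$, and take $a\in A_k$. Nearby $a$-lines are parallel to $\nabla_{F_k}$, and $r_1,\dots,r_{k-1}$ are part of a standard system on such a line. So $r_1$ and $r_2$ are independent. Hence
\[
r_1r_2-r_2r_1=(r_1-1)(r_2-1)-(r_2-1)(r_1-1)
\]
is nonzero and has rank at most two. The commutator is the required element.

If $k\ge4$, then $\vol F_1\ge3$, and Lemma~\ref{lem:vol}(3) gives $N\ge2\cdot3+2+2$. If $k=3$, it gives $N\ge2\vol F_1+2$, so we must show that $\vol F_1\ge4$.

Consider the surjection $\Z F_1/\Z A_2\to\Z A/\Z F_3$. Both groups are generated by $A_3$. Their relations are the projections to $\Z^{A_3}$ of $\ker F_1$ and of $L$. If $x\in\Lambda$ has support $F_1$, then $(x_ay^0_a)$ lies in $\ker F_1\otimes\C$, and its $A_3$-component is a nonzero multiple of that of $y^0$. Since $y^0$ is general, the two groups have the same rank. If $m(F_1,A_2)=1$, the first group is torsion-free, the map is an isomorphism, and $m(F_3)=1$. Therefore $m(F_1,A_2)\ge2$, and likewise $m(F_1,A_3)\ge2$.

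No simplex of $F_1$ contains maximal simplices of both $A_2$ and $A_3$, for then $X_{F_1}$ would be a product and $F_1$ would be defective. Lemma~\ref{lem:vol}(1) now gives $\vol F_1\ge4$.
\end{proof}

For a contact face $F$, let $h_F$ be the linear function equal to $1$ on $F$ and to $0$ on $A\setminus F$.

\begin{lemma}\label{lem:quadratic}
Let $r$ be a meridian of a contact face $F$. There is a number $\alpha$, with $\alpha-h_F(\beta)$ independent of $\beta$, such that $(r-1)(r-e^{2\pi i\alpha})=0$. If $\alpha$ is a positive integer, the solutions in $\im(r-1)$ are holomorphic along $\nabla_F$ and divisible by $D_F^\alpha$.
\end{lemma}

\begin{proof}
Let $D=D_F$ have degree $e$. Use coordinates $(\zeta,z)$ with $\zeta=D$ near a general point of $\nabla_F$. On $\zeta=0$, the vector $(y_a)_{a\in F}$ is conormal to $X_F$ at $dD$. So there are forms $f_j$ of one degree $l$ in the toric ideal of $F$, and holomorphic functions $c_j$, such that
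\[
\sum_jc_j\frac{\partial f_j}{\partial x_a}(dD)=y_a\qquad(a\in F,\ \zeta=0).
\]
Euler's identity for the derivatives of $D$ gives $\sum c_jf_j(dD)=(e-1)\zeta+O(\zeta^2)$. All solutions are annihilated by
\[
\sum_jc_jf_j(\partial)-\partial_\zeta^{l-1}\Big(\sum_{a\in F}y_a\partial_a-h_F(\beta)\Big).
\]
The terms $\partial_z\partial_\zeta^{l-1}$ cancel on $\zeta=0$. So this operator equals
\[
-\big(\zeta\partial_\zeta-h_F(\beta)-\sigma(z)\big)\partial_\zeta^{l-1}
\]
plus terms which lower the order in $\zeta$ by at most $l-2$. Here $\sigma$ does not depend on $\beta$.

Expand a solution $\varphi$ in powers of $\zeta$ and $\log\zeta$. A lowest nonholomorphic term must have exponent $\alpha=h_F(\beta)+\sigma+l-1$. It must be a multiple of $\zeta^\alpha$, or of $\zeta^\alpha\log\zeta$ if $\alpha\in\Z_{\ge0}$. The solution $(r-e^{2\pi i\alpha})\varphi$ has no such term, so it is holomorphic. Both assertions follow.
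\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $F\ne F'$ be contact faces such that the plane $\Lambda_F+\Lambda_{F'}$ is not an intersection of hyperplanes $\xi_i=0$. Then $F$ and $F'$ have disjoint meridians.
\end{lemma}

\begin{proof}
Let $y'$ be a general point of $\nabla_F\cap\nabla_{F'}$ near $y^0$. If $y'\in\nabla_{F''}$, then $\Lambda_{F''}\subset\Lambda_F+\Lambda_{F'}$ by Lemma~\ref{lem:contact}(1). So $F''$ is a contact face. Thus Lemma~\ref{lem:surface} applies at $y'$ with $\mu=0$, and gives orthogonal meridians $r,r'$ of $F,F'$. If $F$ and $F'$ share an element $a$, we choose these meridians on an $a$-line. They are then independent by Proposition~\ref{pro:okubo}.

Suppose that $F\cap F'=\emptyset$. Then no other $\nabla_{F''}$ passes through $y'$. If $r$ or $r'$ is semisimple, orthogonality implies independence. Otherwise the exponents $\alpha,\alpha'$ of Lemma~\ref{lem:quadratic} are integers.

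Let $J$ be the ideal generated by the toric ideal and the entries of $\sum x_ay'_a\,a$. Its zero set lies in $X_F\cup X_{F'}$. Fix $a\in F$ and $a'\in F'$. Then $(x_ax_{a'})^n\in J$ for some $n$ independent of $\beta$. By (P2), we may add a large multiple of $a+a'$ to $\beta$, and so assume that $\alpha,\alpha'\ge n$.

A nonzero solution in $\im(r-1)\cap\im(r'-1)$ is holomorphic at $y'$ and divisible by $(D_FD_{F'})^n$. Its lowest Taylor term is annihilated by $J(\partial)$, and hence by $(\partial_a\partial_{a'})^n$. That term is also divisible by $(\ell\ell')^n$, where $\ell,\ell'$ are the differentials of $D_F,D_{F'}$ at $y'$. But $\ell$ involves $y_a$ and not $y_{a'}$, and $\ell'$ does the opposite. So $(\partial_a\partial_{a'})^n$ is injective on the multiples of $(\ell\ell')^n$. Thus the two images meet trivially. The same argument for $-\beta$ treats the transposes.
\end{proof}

\begin{proposition}\label{pro:three}
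Let $c\ge3$.
\begin{enumerate}
\item There is a disjoint pair of meridians of contact faces whose drops add up to less than $N/2$. In particular, $N\ge9$.
\item There are two contact faces with a common element, each of which has a meridian disjoint from a meridian of some contact face.
\end{enumerate}
\end{proposition}

\begin{proof}
Use $c$ of the forms $\xi_i$ as coordinates on $\Lambda$. Join two coordinates if another form involves both. This graph is connected, by Lemma~\ref{lem:contact}(2). Choose a path with three vertices, and set the other coordinates equal to zero. In the resulting projective plane, the forms define a line arrangement which contains four lines in general position. Its intersection points correspond to contact faces.

Some two intersection points $P,P'$ lie on no common line of the arrangement, since the complex projective plane has no finite projective subplane. Lemma~\ref{lem:disjoint} applies to their faces $F,F'$.

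Suppose first that some line misses both points. Then $F$ and $F'$ share an element $b$ belonging to this line, which proves (2). Say $m(F)\ge m(F')$. At least three lines miss $P$, so $F$ contains three classes and $\vol F\ge3$. There is a third intersection point off the chosen line, so a third contact face contains $b$. By Lemma~\ref{lem:vol}(3),
\[
N>3m(F)+m(F')\ge2\big(m(F)+m(F')\big).
\]

Suppose next that every line passes through $P$ or $P'$. If three lines pass through $P$, intersect two of them with two different lines through $P'$. This gives a pair of points as in the first case. The same holds for $P'$. So we may assume that there are exactly four lines.

Let $B_i\subset A$ be the set of elements whose coordinate defines the $i$th line. The six intersection points give contact faces $F_{ij}=B_i\cup B_j$, with multiplicities $m_{ij}$. Lemma~\ref{lem:disjoint} applies to the three complementary pairs, which proves (2). For $\{i,j,i',j'\}=\{1,2,3,4\}$, Lemma~\ref{lem:vol}(3) gives
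\[
N\ge m_{ij}\vol F_{ij}+m_{ii'}+m_{ij'}\ge2m_{ij}+m_{ii'}+m_{ij'} .
\]
Adding these twelve inequalities gives $\sum_{i<j}m_{ij}\le3N/2$. If (1) fails, they are all equalities. Then each $F_{ij}$ is a square with opposite edges $B_i$ and $B_j$, and no further contact face meets $B_i$. By Lemma~\ref{lem:contact}(2), $A=\bigcup B_i$. So $A$ is the product of a unit segment and a unimodular tetrahedron. All its multiplicities are one, contrary to our assumption.
\end{proof}

\section{Classical Groups}\label{sec:groups}

We say that $\g$ is \emph{classical} if it is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$. We quote two results on a semisimple algebra $\g$ acting irreducibly on $V$.

\begin{enumerate}
\item[(G1)] If $\g$ is normalized by an element of drop one, it is classical \cite[Thm.~1.4]{Kat90}.
\item[(G2)] If $\g$ is simple, $\dim V\ge9$, and $\g$ is normalized by an element of drop two, then $\g$ is classical.
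\end{enumerate}

For $\dim V>10$, (G2) is a case of \cite[Thm.~7.1]{GS03}. In dimensions $9$ and $10$, the other irreducible representations of simple algebras are, up to duality, $S^8\C^2$, $S^9\C^2$, $S^3\C^3$, $S^2\C^4$ (for $\mathfrak{sl}_4$ and $\mathfrak{sp}_4$) and $\wedge^2\C^5$. In each of them, nontrivial elements of the normalizer have drop at least three.

The next lemma is in the spirit of the coordinatization of root-graded Lie algebras \cite{BM92}.

\begin{lemma}\label{lem:three}
Let $V=V_1\oplus V_2\oplus V_3$ with all $V_i\ne0$. For $i=1,2$, suppose that $\g$ is normalized by an element which is a scalar different from $1$ on $V_i$ and the identity on the other two summands. Then there is an ideal $\h\subset\g$, with corresponding tensor factor $W$ of $V$, such that the projections onto the $V_i$ lie in $\End(W)\otimes1$, and $\h$ contains an element of rank one or two on $W$.
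\end{lemma}

\begin{proof}
Conjugation by the two elements gives $\g=\g_0\oplus\g_{12}\oplus\g_{13}\oplus\g_{23}$. Here $\g_0$ is block diagonal, and $\g_{ij}=\g_{ji}$ lies in $\Hom(V_j,V_i)\oplus\Hom(V_i,V_j)$. The summands are orthogonal for the Killing form. Let $R_{ij}$ be the projection of $\g_{ij}$ to $\Hom(V_j,V_i)$, and let $\{i,j,l\}=\{1,2,3\}$. Taking brackets gives $R_{ij}R_{jl}\subset R_{il}$. So $R_{il}V_l\oplus R_{jl}V_l\oplus V_l$ is stable under $\g$, and hence $R_{il}V_l=V_i$.

An element of $\g_{ij}$ which is orthogonal to $[\g_{il},\g_{jl}]$ commutes with $\g_{il}$ and with $\g_{jl}$. It then kills $R_{il}V_l$ and $R_{jl}V_l$, so it is zero. Hence $\g_{ij}=[\g_{il},\g_{jl}]$ and $R_{ij}=R_{il}R_{lj}$. It follows that
\[
R=\sum_{i\ne j}(R_{ij}+R_{ij}R_{ji})
\]
is an associative algebra.

The $\g_{ij}$ generate an ideal $\h\subset R$. The complementary ideal lies in $\g_0$, so it commutes with the three projections. These therefore lie in $\End(W)\otimes1$, and $R=\End(W)\otimes1$. We may now assume that $V=W$ and $R_{ij}=\Hom(V_j,V_i)$.

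Suppose that $\g$ contains a nonzero element of some $\Hom(V_j,V_i)$ with $i\neq j$. Its bracket with a suitable element of $\g_{jl}$ has rank one. Otherwise each $\g_{ij}$ consists of the elements $f-f^*$, for a linear bijection $f\mapsto f^*$ from $\Hom(V_j,V_i)$ to $\Hom(V_i,V_j)$. Taking brackets gives $(fg)^*=g^*f^*$ for $g\in\Hom(V_l,V_j)$. So $f\Hom(V_l,V_j)$ and $\Hom(V_j,V_l)f^*$ have the same dimension. That is, $\rank f=\rank f^*$. Take $f$ of rank one.
\end{proof}

\begin{lemma}\label{lem:pure}
Assume that $w\ge3$, and let $r,r'$ be disjoint meridians of contact faces. Then each of them lies in $\End(W_j)\otimes1$ for some $j$. If their drops add up to less than $N/2$, then some $\g_j$ contains an element of rank one or two on $W_j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:quadratic}, $r$ is either semisimple with two eigenvalues, or $X=r-1$ is an element of $\g$ with $X^2=0$. In the second case $X$ lies in a single $\g_j$, since the mixed terms of $X^2$ cannot cancel. The same holds for $r'$ and $X'=r'-1$. We construct a decomposition as in Lemma~\ref{lem:three}, except that $V_3$ may be zero.

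If both are semisimple, take $V_1=\im(r-1)$ and $V_2=\im(r'-1)$.

If only $r'$ is semisimple, take $V_2=\im(r'-1)$. The elements of $\g$ which commute with $r'$ and kill $V_2$ form an ideal in a reductive centralizer, and this ideal contains $X$. Choose an $\mathfrak{sl}_2$-triple for $X$ in it. The central involution of this $SL_2$ lies in a single factor. It acts by $-1$ on a space $V_1$ of dimension $2\drop(r)$.

If both are unipotent, choose an $\mathfrak{sl}_2$-triple for the square-zero element $X+X'$, and let $Y$ be its opposite nilpotent element. By independence, $X$ and $X'$ map complementary summands of the weight space $-1$ onto complementary summands of the weight space $1$, and they kill the other weight spaces. So $[X,Y]$ and $[X',Y]$ are semisimple with eigenvalues $0,\pm1$ and with zero product. Their exponentials at $\pi i$ are involutions. These act by $-1$ on spaces $V_1$ and $V_2$ of dimensions $2\drop(r)$ and $2\drop(r')$.

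Suppose that $V_3\ne0$; this holds whenever the drops add up to less than $N/2$. Apply Lemma~\ref{lem:three}. On a product of two or more factors, a nonzero element of the Lie algebra has rank at least $w\ge3$. So $\h$ is simple, and both assertions follow. If $V_3=0$, then $r$ and $r'$ are not both semisimple, by Lemma~\ref{lem:contact}(3). If one of them is semisimple, it is a polynomial in the involution attached to the other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
For $N=2$ there is nothing to prove. Let $N>2$. By Proposition~\ref{pro:irr}, $\g$ is irreducible. If some contact face has multiplicity one, then (G1) applies. So we may use the results of \S\ref{sec:def}.

If $c=2$, then $t=1$ by Proposition~\ref{pro:two} and Lemma~\ref{lem:tensor}. Thus $\g$ is classical by (G1) or (G2).

Let $c\ge3$, and suppose that $t>1$. By Proposition~\ref{pro:three}(1), some meridian has drop less than $N/4$. So $w\ge3$ by Lemma~\ref{lem:tensor}. By Proposition~\ref{pro:three}(2) and Lemma~\ref{lem:pure}, two members of a standard system on some $a$-line each act on a single factor. Their images meet trivially, so this is the same factor, say $W_1$. The sum of the two images is
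\[
B=B_1\otimes W_2\otimes\dots\otimes W_t,\qquad\dim B_1\ge2 .
\]
By Proposition~\ref{pro:irr}, another member $g$ of the system moves the first factor, say to the second. We can fix nonzero vectors $v_2,\dots,v_t$ such that, for all $v_1\in B_1$, both $v=v_1\otimes\dots\otimes v_t$ and $gv$ lie in $B$. Then $gv-v\in B\cap\im(g-1)=0$. This says that $g$ maps all of $B_1$ into the line spanned by $v_2$, which is absurd. Hence $t=1$. Lemma~\ref{lem:pure} gives an element of $\g$ of rank one or two. Exponentiate it and apply (G1) or (G2).

So $\g$ is classical. It differs from $\mathfrak{sl}(V)$ if and only if $V^*\simeq V\otimes\chi$ for a character $\chi$ of $\pi_1(U)$. By Lemma~\ref{lem:contact}(3), such a $\chi$ is trivial on the nontoric meridians. Lemmas~\ref{lem:walls}(2) and \ref{lem:sign} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The reduction procedure writes $V$ as a sum of $N/N_0$ blocks $V_j$, which $G$ permutes transitively. Projectively, the stabilizer of a block acts on it through a subgroup of finite index in the monodromy group of $(A_0,\beta_0)$. So $H$ acts on each block through $H_0=H(A_0,\beta_0)$. We may assume that $H_0\ne1$. We must show that no simple ideal of $\g$ acts nontrivially on two blocks.

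We claim that a meridian of a contact face of $A$ preserves each block, and acts on it either trivially or as a meridian of a contact face of $A_0$. Moreover, every contact face of $A_0$ occurs in this way. This property is clearly unaffected by repeating a point.

Consider an isogeny as in Lemma~\ref{lem:walls}(3). It maps $\nabla_{A'}$ onto $\nabla_A$, by the first paragraph of \S\ref{sec:red}. So it maps the divisors of contact faces to divisors of contact faces. Conversely, each component of the preimage of such a divisor contains a translate of $\nabla_{A'}$. Suppose that this component is a singular divisor $\nabla_F$ of $\cM'$. Then \eqref{eq:proj} is an equality for $A'$, by dimension. So $\nabla_{A'}\subset\nabla_F$, and $F$ is a contact face. The claim follows by induction. We also see that $c$ is the same for $A$ and $A_0$.

By the claim, the blocks are local systems near $y^0$. The multiplicities of their intersection complexes along $\nabla_A$ add up to one. Let $V_1$ be the block of multiplicity one, and suppose that $V_j$, with $j\ne1$, shares a simple ideal with it.

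Then $V_j\simeq V_1$ or $V_j\simeq V_1^*$ as $\g$-modules. This needs an argument only if $H_0$ is $SO_4$ or $SO_8$. In those cases some contact face of $A_0$ has multiplicity one, by Propositions~\ref{pro:two} and \ref{pro:three}. So some element of $G$ preserves all blocks and acts on $V_1$ as a reflection. It interchanges the two simple ideals of $\mathfrak{so}_4$, or the two spin representations of $\mathfrak{so}_8$, and it preserves $V_j$. Hence $V_j\simeq V_1$.

Near $y^0$, the local system $V_j$ is therefore $V_1\otimes\chi$ or $V_1^*\otimes\chi$ for a character $\chi$. If $N_0>2$, the local meridians have drop less than $N_0/2$ on each block. So $\chi=1$, and $V_j$ also has multiplicity one. This is a contradiction. If $N_0=2$, then $c=1$. The only local meridian is nonscalar on $V_1$ and trivial on $V_j$, which is again a contradiction. So $V_1$ shares no simple ideal with another block. By transitivity, no block does.
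\end{proof}

\section{Kamp\'e de F\'eriet Series}\label{sec:kdf}

As an illustration, consider
\[
\sum_{i,j\ge0}\frac{(\mathbf a)_{i+j}\,(\mathbf b)_i\,(\mathbf c)_j}{(\mathbf a')_{i+j}\,(\mathbf b')_i\,(\mathbf c')_j}\,z_1^iz_2^j .
\]
Each symbol is a product of Pochhammer symbols over a list of parameters, and the factorials are included in $\mathbf b'$ and $\mathbf c'$. Let the lists $\mathbf b,\mathbf b'$ have length $n_1$, the lists $\mathbf c,\mathbf c'$ length $n_2$, and the lists $\mathbf a,\mathbf a'$ length $n_3$.

The walls have labels $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$, and $N=n_1n_2+n_1n_3+n_2n_3$. The image of $\nabla_A$ is the point $(1,1)$. The meridians around $z_2=1$, $z_1=1$ and $z_1=z_2$ have drops $n_1$, $n_2$ and $n_3$. If all $n_i\ge2$, none of them is a pseudo-reflection.

By \eqref{eq:nonres}, nonresonance means that none of the numbers
\[
a-a',\quad b-b',\quad c-c',\quad b+c-a',\quad b'+c'-a
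\]
is an integer, where each letter runs through its list. The system is reduced if, for instance, neither $\mathbf b'$ nor $\mathbf c'$ is invariant modulo $\Z$ under a nontrivial shift. Take
\[
\mathbf b=\mathbf c=\mathbf a'=(\tfrac12,\tfrac12),\qquad \mathbf b'=\mathbf c'=(1,1),\qquad \mathbf a=(\tfrac13,\tfrac23).
\]
There are solutions involving $\log z_1$, so $G$ contains a nontrivial unipotent element and $H\ne1$. The point $p$ corresponding to $i=j=0$ is a center. We have $d=10$, and eight of the twelve coordinates of $p$ differ from $1$. Theorem~\ref{thm:reduced} gives $H=SO_{12}$.

\end{document}
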